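\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ground states of quasicrystal Hamiltonians]{Ground states of Penrose and Ammann--Beenker Hamiltonians at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nearest-neighbor Hamiltonians on the Penrose and Ammann--Beenker tilings whose coefficients obey a local rule that respects the symmetry of the tiling. For every such operator, including the standard hopping model, we prove that the positive ground state is unique and has the form predicted by Kalugin and Katz: it is a quasiperiodic function times the exponential of a multiple of the height function. No smallness assumption is made. We deduce a two-sided power law for the integrated density of states at the edge of the spectrum. The proofs rest on a scale-invariant Harnack inequality, which we derive from the mirror symmetry of the singular tilings.
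\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine the structure of the ground state for the two standard models of a planar quasicrystal. The detailed spectral theory of planar quasicrystals has been developed mainly for separable operators. For square Fibonacci Hamiltonians one knows, for example, regimes with absolutely continuous density of states \cite{DGS} and with mixed interval-Cantor spectrum \cite{FTY}. Fillman, Takahashi, and Yessen \cite{FTY} present these operators as a step towards the Penrose tiling, where neither separation of variables nor a trace map is available.

Much less is known on the Penrose tiling itself. The integrated density of states exists \cite{LS}, it can have jumps caused by finitely supported eigenfunctions \cite{KS,DEFM}, and Laplacians obey Gaussian heat kernel bounds \cite{HHLP}. For eigenfunctions of unbounded support, Kalugin and Katz \cite{KK} proposed a substitute for Bloch waves, and they predicted that the ground state has this form. We prove their prediction for all symmetric nearest-neighbor models.

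\subsection{Models and main results}

We use the cut-and-project description of the tilings \cite{dB,Be,BG}. It involves a root of unity $\zeta$, an automorphism $x\mapsto x^*$ of $\mathbb Q(\zeta)$, a unit $s$ with $s^*=-1/s$, an ideal $\Lambda\subset\Z[\zeta]$, and open convex windows $W(x)$, $x\in\Z[\zeta]$.

\begin{itemize}
\item \emph{Penrose.} Here $\zeta=e^{2\pi i/5}$, $\zeta^*=\zeta^2$, $s=\frac{1+\sqrt5}{2}$, and $\Lambda=(1-\zeta)\Z[\zeta]$. The \emph{index} of $x=\sum k_j\zeta^j$ is $\sum k_j \bmod 5$. For index $0,1,2,3,4$, the window is $\emptyset,P,-sP,sP,-P$, where $P$ is the pentagon with corners $\zeta^j$.
\item \emph{Ammann--Beenker.} Here $\zeta=e^{2\pi i/8}$, $\zeta^*=\zeta^3$, $s=1+\sqrt2$, and $\Lambda=\Z[\zeta]$. The window is always the octagon spanned by the points $\frac12(\pm1\pm\zeta\pm\zeta^2\pm\zeta^3)$.
\end{itemize}

A line containing a side of some polygon $x^*-W(x)$ is called \emph{singular}. A point $w\in\C$ on no singular line is called \emph{regular}. For regular $w$,
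\[
T_w=\{x\in\Z[\zeta]: x^*-w\in W(x)\}
\]
is the vertex set of a rhombus tiling, whose edges are the pairs $x\sim y$ at distance one. Two tilings \emph{agree} on a set if they have the same vertices there. Let $\cT$ consist of the tilings that agree on each ball with some $T_w$. Up to isometry, these are all the Penrose (or Ammann--Beenker) tilings. The family $\cT$ is preserved by the group $\Gamma$ generated by $x\mapsto\zeta x$, $x\mapsto-x$, $x\mapsto\bar x$, and the translations by $\Lambda$.

For $T\in\cT$, consider on $\ell^2(T)$ the operator
\begin{equation}\label{eq:H}
(H_T\phi)(x)=-\sum_{y\sim x}p_T(x,y)\phi(y)+q_T(x)\phi(x),
\end{equation}
where $p_T(x,y)=p_T(y,x)>0$ and $q_T$ is real. We call $H$ \emph{admissible} if there is $\rho_0\ge2$ such that
\[
p_{T'}(gx,gy)=p_T(x,y)\quad\text{and}\quad q_{T'}(gx)=q_T(x)
\]
whenever $g\in\Gamma$ and $gT$ agrees with $T'$ on the ball $B(gx,\rho_0)$. This holds if the coefficients depend only on the congruence class of a bounded neighborhood. The main example is the hopping model $p=1$, $q=0$. Another is $p=1$, $q(x)=\lambda\deg x$, with any $\lambda\in\R$.

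The number $E_0=\inf\operatorname{spec}H_T$ does not depend on $T$. A \emph{solution} on a set is a function that satisfies $H_Tv=E_0v$ at the vertices of that set.

\begin{thm}\label{thm:harnack}
Let $H$ be admissible. There are constants $K$ and $C$ such that, for all $T\in\cT$, $z\in\C$, and $r\ge1$, any two positive solutions $v,v'$ on $B(z,Kr)$ satisfy
\[
\max_{B(z,r)} v/v'\le C\min_{B(z,r)} v/v'.
\]
Every $T\in\cT$ carries a positive solution $\psi_T$, which is unique up to a constant factor. It is not square summable, and $E_0$ is not an eigenvalue of $H_T$.
\end{thm}

To describe $\psi_T$, recall that the matching rules put arrows on the edges. The arrows are determined locally and $\Gamma$-equivariantly by the tiling \cite{dB,Be,BG}. In the Penrose case we keep only the arrows on the edges joining index $2$ to index $3$. In both cases the arrows have zero circulation around each tile. They therefore define, up to an additive constant, a \emph{height function} $h_T:T\to\Z$, which increases by one along each arrow and is unchanged along the other edges. It is unbounded, with logarithmic growth \cite{Su,MJKMP}.

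Sutherland \cite{Su} constructed potentials for which $e^{\kappa h}$ is an exact ground state, and further specially tuned examples appear in \cite{RGS}. Kalugin and Katz \cite{KK} found numerically that the ground state of the hopping model differs from such a function by a factor which is continuous on the hull. The computations in \cite{MJKMP} support the same form for $q=\lambda\deg$; see \cite{YT} for recent related work. We know of no proof in the literature. The following is our main result.

\begin{thm}\label{thm:KK}
Let $H$ be admissible. There are $\kappa\in\R$ and $C,\beta>0$ such that, for every $T\in\cT$ and a suitable normalization,
\[
\psi_T(x)=u_T(x)\,e^{\kappa h_T(x)},\qquad C^{-1}\le u_T\le C.
\]
Moreover, $|u_T(x)-u_{T'}(gx)|\le Cr^{-\beta}$ whenever $g\in\Gamma$ and $gT$ agrees with $T'$ on $B(gx,r)$.
\end{thm}

The number $\kappa$ also governs the spectrum near $E_0$. Let $k$ be the integrated density of states of $H$, that is, the limit of the normalized eigenvalue counting functions of its restrictions to large balls \cite{LS}.

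\begin{thm}\label{thm:ids}
Let $H$ be admissible, and define $\dd\ge2$ by
\[
s^{2\dd}+s^{-2\dd}=
\begin{cases}
5+2\cosh2\kappa&\text{(Penrose)},\\
18+16\cosh2\kappa&\text{(Ammann--Beenker)}.
\end{cases}
\]
There is $C$ such that $C^{-1}\varepsilon^{2/\dd}\le k(E_0+\varepsilon)\le C\varepsilon^{2/\dd}$ for $0<\varepsilon\le1$.
\end{thm}

\begin{rem}
We comment on the scope of these results.
\begin{enumerate}
\item However strong the potential, the ground state does not localize and there are no Lifshitz tails. If $\kappa=0$, the ground state is bounded above and below. If $\kappa\ne0$, then $\dd>2$, and the ground state is multifractal, with the dimensions that were derived from the ansatz in \cite{MJKMP}.
\item Every real $\kappa$ occurs, as Sutherland's examples show. We do not evaluate $\kappa$ for the hopping model. That it is nonzero there is known only numerically \cite{KK,MJKMP}.
\item The graphs are bipartite, so $-H$ is unitarily equivalent to an admissible operator. The theorems therefore describe the top of the spectrum as well. We make no claim about interior energies.
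\end{enumerate}
\end{rem}

\section{Proof of Theorems \ref{thm:harnack}, \ref{thm:KK}, and \ref{thm:ids}}

When $w$ crosses a singular line, the tiling changes along one strip, called a worm. The tilings before and after the change are mirror images of each other, a fact that goes back to de Bruijn \cite{dB}. Our starting point is that the maximum principle then bounds the effect of the change on the ground state, at any coupling. This provides approximate symmetries at every scale, from which we obtain Theorem~\ref{thm:harnack}. For Theorem~\ref{thm:KK} we show that the effect is asymptotically a constant factor on each side of the worm, which $e^{\kappa h}$ reproduces. An averaging argument along symmetry axes then shows that the remaining factor is quasiperiodic.

Several tools are borrowed. Reflections were used to prove a Harnack inequality by Barlow and Bass \cite{BB}. Discrete extremal length is due to Duffin \cite{Du}, and our gluing of crossings is in the spirit of the Russo--Seymour--Welsh estimates for resistances in \cite{BDG}. The proof of Lemma~\ref{lem:bhp} follows De Silva and Savin \cite{DS}; compare \cite{BM}.

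\subsection{Background}

We normalize $E_0=0$. The constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $H$, and on a parameter $L$ when one is present. The positive exponents $\alpha,\beta$ may decrease from one statement to the next. All radii are taken larger than a suitable constant; bounded scales are covered by \eqref{eq:local} below. For a ball $B$, the concentric ball $\lambda$ times as large is $\lambda B$.

For $g\in\Gamma$, let $g^*$ be the isometry with $g^*x^*=(gx)^*$. Then $gT_w=T_{g^*w}$. A \emph{mirror} is the axis $\ell$ of a reflection $R\in\Gamma$, and $\ell^*$ denotes the axis of $R^*$. Put $\ell_0=i\R$ in the Penrose case and $\ell_0=\R+i/2$ in the Ammann--Beenker case. The images of this mirror under $\Gamma$ are the \emph{worm axes}.

Inspection of the windows shows that each side of $x^*-W(x)$ lies on $\ell^*$ for a worm axis $\ell$ with $\dist(x,\ell)\le1$. (In the Penrose case the corners of $W(x)$ are points $y^*$ with $|y|\le1$ and $x-y\in\Lambda$. In the other case the distance is $(\sqrt2-1)/2$.) Thus the singular lines are exactly the conjugates of the worm axes.

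Suppose that $w$ lies on just one singular line $\ell^*$, and let $R$ be the reflection in $\ell$. Approaching $w$ from the two sides produces two tilings, $T$ and $RT$. They agree at distance greater than $1$ from $\ell$. We call the passage from one to the other a \emph{flip} with axis $\ell$.

Let $\cY_{\ell_0}$ be the family of tilings obtained in this way from one fixed side of $\ell_0^*$. The real line is a mirror but not a worm axis, and we put $\cY_\R=\{T_w: w\in\R\text{ regular}\}$. The tilings in $\cY_\R$ are exactly symmetric about $\R$.

We need two arithmetic facts.

\begin{enumerate}
\item[(A1)] The pairs $(t,t^*)$, with $t\in\Lambda$ parallel to a given mirror, form a planar lattice invariant under $(t,t^*)\mapsto(st,-t^*/s)$. Hence the number of them in a product of segments of lengths $a,b$ is $O(1+ab)$, and it is positive once $ab\ge C$. The same count holds for the pairs $(\ell,\ell^*)$ in two strips of widths $a,b$, when $\ell$ runs over the parallel mirrors of one of the finitely many $\Gamma$-orbits. Likewise, a product of discs of radii $a,b$ with $ab\ge C$ contains a pair $(t,t^*)$ with $t\in\Lambda$.
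\item[(A2)] If two mirrors cross at $y$, then $y$ is fixed by a rotation in $\Gamma$. So $y\in\frac1{10}\Z[\zeta]$, and the conjugate lines cross at $y^*$. Distinct such points satisfy $|y-y'|\,|y^*-y'^*|\ge1/100$.
\end{enumerate}

Given a ball $B$, consider the worm axes $\ell$ within distance $1$ of $B$. The lines $\ell^*$ cut the plane into open convex polygons, the \emph{cells} of $B$. The pattern $T_w\cap B$ is constant on each cell.

\begin{lem}\label{lem:geom}
\begin{enumerate}[\rm(a)]
\item If $T_w$ and $T_{w'}$ agree on $B(z,r)$, then $w,w'$ lie in one cell of $B(z,r-C)$, and $|w-w'|\lesssim1/r$. In particular, each $T\in\cT$ has a well-defined limiting parameter $w(T)$.
\item Let $B$ have radius $\rho$. One can pass from any $T$ to any $T'$ in $O(1+\rho|w(T)-w(T')|)$ steps, each of which is a flip or leaves the tiling unchanged on $B$. If $T,T'$ agree on $B(x,r)\cup B(y,r)$, the flip axes can be taken at distance at least $r-C$ from $x$ and $y$.
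\item Each cell of $B(z,r)$ contains a disc of radius $\gtrsim1/r$.
\item Given $T,T',z,z',r$, there is $t\in\Lambda$ with $|z+t-z'|\lesssim r$ such that $T+t$ and $T'$ agree on $B(z+t,r)$. If $m\in\{\R,\ell_0\}$, $T,T'\in\cY_m$, and $z,z'\in m$, then $t$ can be taken parallel to $m$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) After a perturbation, no point of $[w,w']$ lies on two singular lines. Let $v$ be a regular point of this segment. The windows are convex, so $T_v$ contains the vertices and edges of $T_w$ in $B(z,r)$. It also contains the tiles, since no tile has twice the area of another. Thus $T_v$ is constant on $B(z,r-2)$. On the other hand, by (A1), crossing $\ell^*$ changes a vertex within bounded distance of each point of $\ell$. This proves the first assertion. The cells have diameter $\lesssim1/r$ by (A1).

(b) Approximate $T,T'$ by regular tilings and follow a segment as in (a). Perform a flip each time it passes from one cell of $B$ to another. The number of flips is bounded by (A1), and the last assertion follows from (a).

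(c) The corners of a cell are points $y^*$ with $y\in B(z,Cr)$. By (A2), its sides have length $\gtrsim1/r$. Only finitely many directions occur, so the claim follows.

(d) By (c) and (A1), we can choose $t$ so that $w(T')-t^*$ lies in a cell giving the pattern of $T$ on $B(z,r)$. Along $m$ we argue in the same way. By (A2), the cell boundaries that cross $m^*$ cut it into intervals of length $\gtrsim1/r$.
\end{proof}

Finally, we recall two standard facts about \eqref{eq:H}. If $v\ge0$, $-1\le E\le0$, and $(H-E)v\ge0$ at $x$, then
\begin{equation}\label{eq:local}
v(y)\lesssim v(x)\quad\text{for }y\sim x.
\end{equation}
Next, let $Q_T(\phi)=\langle\phi,H_T\phi\rangle$, and write $\nabla$ for the difference along an edge. If $\phi\ge0$ is finitely supported and $v$ is a positive solution near its support, then
\begin{equation}\label{eq:gsr}
Q_T(\phi)=\sum_{xy}p\,v(x)v(y)\Big|\nabla\frac\phi v\Big|^2
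\ge\sum_{xy}p\,\phi(x)\phi(y)\Big|\nabla\log\frac\phi v\Big|^2.
\end{equation}
The sums run over edges, the second over those with $\phi(x)\phi(y)>0$. The inequality follows from $|\sinh a|\ge|a|$.

\subsection{Proof of Theorem \ref{thm:harnack}}

We extend positive solutions to the plane by taking the value at a nearest vertex. By \eqref{eq:local}, the choice affects only constants.

\begin{lem}\label{lem:refl}
Every $T\in\cT$ carries a positive solution $\psi$. If $T$ and $RT$ are related by a flip, it can be chosen so that $\psi\circ R\asymp\psi$ on the whole plane.
\end{lem}

\begin{proof}
For $-1<E<0$ and $o\in T$, the function $v=(H-E)^{-1}\delta_o$ is positive and square summable. Normalize it at a fixed vertex, and let $E\to0$ and $o\to\infty$. By \eqref{eq:local}, a subsequence converges to a positive solution.

In the case of a flip, keep $o$ within distance $1$ of the axis. Let $D$ be the set of vertices on one side of the axis at distance greater than $\rho_0+5$ from it. Let $\partial D$ be the set of their neighbors outside $D$. Both $v$ and $v\circ R$ are annihilated by $H_T-E$ on $D$. By \eqref{eq:local}, $f=Cv-v\circ R$ is nonnegative on $\partial D$ for a uniform $C$. Hence $g=f^-1_D$ satisfies $\langle g,(H-E)g\rangle\le0$, which forces $g=0$. The same argument applies on the other side, and \eqref{eq:local} covers the strip in between.
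\end{proof}

This lets us move test functions from one tiling to another.

\begin{lem}\label{lem:transplant}
Suppose $|w(T)-w(T')|\le L/r$, and let $\phi\ge0$ on $T$ be supported in a ball $B$ of radius $Lr$. There are a function $\phi'$ on $T'$ and a map $\pi:T'\to T$ such that
\[
|\pi x-x|\lesssim1,\qquad\phi'\asymp\phi\circ\pi,\qquad Q_{T'}(\phi')\lesssim Q_T(\phi).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:geom}(b), applied to $2B$, it suffices to treat one flip $T'=RT$. Take $\psi$ from Lemma~\ref{lem:refl}, so that $\psi'=\psi\circ R$ is a solution on $T'$. Let $\pi$ choose a nearest vertex, and put $\phi'=\psi'\cdot(\phi/\psi)\circ\pi$. Neighbors in $T'$ are sent to vertices at bounded graph distance in $T$, and $\psi'\asymp\psi$. The identity in \eqref{eq:gsr} now gives the bound on $Q_{T'}(\phi')$.
\end{proof}

Given $T$, $z$, and $r$, an \emph{$L$-symmetry} is a product of at most $L$ reflections in mirrors $\ell$ with
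\[
\dist(z,\ell)\le Lr,\qquad\dist(w(T),\ell^*)\le L/r.
\]
By (A1), the number of $L$-symmetries $g$ is bounded in terms of $L$. Each satisfies $|w(gT)-w(T)|\le2L^2/r$.

\begin{lem}\label{lem:web}
For each $L\ge1$ there is $L'$ with the following property. If $\gamma\subset B(z,Lr)$ is a polygonal curve of diameter at least $r/L$, then the union of its images under the $L'$-symmetries contains a closed curve in $B(z,2r)$ surrounding $B(z,r)$.
\end{lem}

\begin{proof}
Pass to a subcurve of diameter $d=r/(1000L)$. For large $L'$, the permitted mirrors parallel to each $\zeta^j$ are spaced at most $d/10$ apart, by (A1). So $\gamma$ contains an arc joining two parallel permitted mirrors at distance at least $d/2$. Unfold this arc using the two reflections. With $O(L)$ copies we obtain a curve that follows a segment of length $10r$ within distance $d$.

Products of two parallel reflections are translations, and with these we can move the curve to within $d$ of any prescribed position. Two reflections with adjacent directions rotate it by $72^\circ$ or $90^\circ$. Place four copies along the extended sides of a rhombus with this angle, center $z$, and inradius $1.1r$. The circumradius is less than $1.9r$, so the four copies contain the required curve.
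\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
We first find a \emph{bounded} positive solution $v_0$ on some $T_0\in\cT$. For $E<0$, the function $(H-E)^{-1}1$ is bounded, since the resolvent kernel decays exponentially. By the Schur test, its supremum is at least $\|(H-E)^{-1}\|=1/|E|$. Divide by the supremum, recenter at a vertex where the value exceeds $1/2$, and let $E\to0$ along a subsequence.

Give $T_0$ the conductances $c=p\,v_0(x)v_0(y)$. Let $\sigma(z')$ be the least energy $\sum c|\nabla\eta|^2$ of a function equal to $1$ on $B(z',r)$ and to $0$ outside $B(z',2r)$. It is bounded in $z'$, so we may choose $z_0$ with $\sigma_0:=\sigma(z_0)\ge\frac12\sup\sigma$. The maximum of boundedly many minimizers is a function $\eta$ of energy $\lesssim\sigma_0$, equal to $1$ on $B(z_0,4r)$ and to $0$ outside $B(z_0,7r)$. By \eqref{eq:gsr}, $\phi=v_0\eta$ has $Q(\phi)\lesssim\sigma_0$. By Lemma~\ref{lem:geom}(d), we may assume that $|z_0-z|\lesssim r$ and that $T_0$ agrees with $T$ on $B(z_0,8r)$.

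Choose $L$ with $B(z_0,8r)\subset B(z,Lr)$, and let $g$ be an $L'$-symmetry. Use Lemma~\ref{lem:transplant} to move $\phi\circ g^{-1}$ from $gT$ to $T$. The resulting function $\phi_g$ has $Q(\phi_g)\lesssim\sigma_0$. It is comparable to $v_0(x)$ near $gx$ for $x\in B(z_0,3r)$. We fix $K$ so that all the $\phi_g$ are supported in $B(z,Kr/2)$.

Let $F=\log(v/v')$. Applying \eqref{eq:gsr} to both $v$ and $v'$ gives
\[
\sum_{xy}p\,\phi_g(x)\phi_g(y)|\nabla F|^2\le4Q(\phi_g)\lesssim\sigma_0.
\]
For an edge $e$ in $B(z_0,3r)$, let $\theta(e)$ be the sum, over all $g$, of the oscillation of $F$ on the $3$-neighborhood of $ge$. The last display shows that $\sum c\,\theta^2\lesssim\sigma_0$.

Let $\gamma$ be a path of least $\theta$-length $\lambda$ from $B(z_0,r)$ to the complement of $B(z_0,2r)$. Using the truncated $\theta$-distance as a competitor for $\sigma_0$, we get $\lambda^2\sigma_0\le\sum c\,\theta^2$. Thus $\lambda\lesssim1$. Consequently $F$ has bounded oscillation on the $1$-neighborhood of the closed curve that Lemma~\ref{lem:web} builds from $\gamma$. The maximum principle for $v/v'$ yields the Harnack inequality.

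By the usual covering and iteration, positive solutions on $B(z,\rho)$ satisfy
\begin{equation}\label{eq:holder}
\osc_{B(z,r)}\log(v/v')\lesssim(r/\rho)^\alpha,\qquad r\le\rho/2.
\end{equation}
Letting $\rho\to\infty$ proves that $\psi_T$ is unique.

Now let $R$ be a reflection permitted in an $L$-symmetry, and pass from $T$ to $RT$ by Lemma~\ref{lem:geom}(b). Lemma~\ref{lem:refl} and \eqref{eq:holder} show that $\psi_T\circ R\asymp\lambda\psi_T$ on $B(z,2Lr)$ for some $\lambda>0$. Evaluating on the axis gives $\lambda\asymp1$. Composing such estimates, with a larger $L$, we obtain
\begin{equation}\label{eq:invariance}
\psi_T\circ g\asymp\psi_T\quad\text{on }B(z,Lr),\text{ for every $L$-symmetry }g.
\end{equation}
In particular, $\psi_T\gtrsim\psi_T(z)$ at arbitrarily distant points, so $\psi_T\notin\ell^2$. An eigenfunction at the bottom of the spectrum could be chosen positive, so none exists.
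\end{proof}

\subsection{Proof of Theorem \ref{thm:KK}}

Give $T$ the conductances $c=p\,\psi_T(x)\psi_T(y)$. Then $f$ is harmonic exactly when $f\psi_T$ is a solution. The \emph{dual network} has a vertex at the center of each tile, and conductance $1/c$ across each edge.

In either network, $\cE_B(f)$ denotes the energy of $f$ on the edges in $B$. Let $\sigma(B)$ and $\sigma^\dagger(B)$ be the least energies, primal and dual, of a function equal to $1$ on $B$ and to $0$ outside $2B$.

\begin{lem}\label{lem:cap}
\begin{enumerate}[\rm(a)]
\item If $B_1\subset LB_2$ and $B_2\subset LB_1$, then $\sigma(B_1)\asymp\sigma(B_2)\asymp1/\sigma^\dagger(B_2)$.
\item If $f$ is harmonic on $10B$, then
\[
\sigma(B)(\osc_{B/2}f)^2\lesssim\cE_{3B}(f)\lesssim\sigma(B)(\osc_{10B}f)^2.
\]
If also $f\ge0$, then $\max_{B/2}f\lesssim\min_{B/2}f$.
\item If $f\ge0$ is subharmonic on $10B$ and vanishes on a half-plane meeting $B/2$, then $\max_{B/2}f\le(1-c_1)\max_{10B}f$, where $c_1>0$ is a constant.
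\end{enumerate}
Parts {\rm(b)} and {\rm(c)} also hold in the dual network, with $\sigma^\dagger$ in place of $\sigma$.
\end{lem}

\begin{proof}
Let $\theta$ be the absolute value of the unit dual current from $B_2$ to the complement of $2B_2$, so that $\sum c\,\theta^2=1/\sigma^\dagger(B_2)$. For an edge $e$ in $3B_1$, let $\hat\theta(e)$ be the sum of $\theta$ over the $3$-neighborhoods of the images $ge$, with $g$ as in Lemma~\ref{lem:web}. Every closed curve surrounding $B_2$ in $2B_2$ is crossed by the whole current. So every path from $B_1$ to the complement of $2B_1$ has $\hat\theta$-length at least $1$. By \eqref{eq:invariance},
\begin{equation}\label{eq:capupper}
\sigma(B_1)\le\sum c\,\hat\theta^2\lesssim1/\sigma^\dagger(B_2).
\end{equation}

Next, let $\theta\ge0$ be any function on the edges. Average the $\theta$-lengths of the boundaries of the level sets of the minimizer for $\sigma^\dagger(B)$, and apply Cauchy--Schwarz. This produces a primal cycle $\gamma$ in $\frac94B$, surrounding $\frac34B$, with
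\begin{equation}\label{eq:cycle}
\Big(\sum_\gamma\theta\Big)^2\le\sigma^\dagger(B)\sum_{3B}c\,\theta^2.
\end{equation}
The same holds with the two networks exchanged.

Let $B'$ be $B$ translated by $3/2$ times its radius. Every such cycle meets $B'$ and leaves $2B'$. Taking for $\theta$ the gradient of the minimizer for $\sigma(B')$ gives $\sigma^\dagger(B)\sigma(B')\ge1$. Together with \eqref{eq:capupper}, this proves (a).

The first inequality in (b) follows from \eqref{eq:cycle} and the maximum principle. For the second, subtract a constant from $f$ and use the identity $\cE(\eta f)=\sum c\,f(x)f(y)|\nabla\eta|^2$, where $\eta$ is the minimizer for $\sigma(4B)$.

If $v$ is positive and superharmonic on $9B$, the computation behind \eqref{eq:gsr} gives $\cE_{3B}(\log v)\le\cE(\eta)\lesssim\sigma(B)$. By \eqref{eq:cycle}, $v$ varies by a bounded factor along some cycle $\gamma$. Hence $\min_{B/2}v\gtrsim\max_\gamma v$. This gives the Harnack inequality in (b). Applied to $\max_{10B}f-f+\varepsilon$ with $\varepsilon\downarrow0$, it gives (c).
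\end{proof}

We shall work with two kinds of half-planes $D$.
\begin{itemize}
\item For $T\in\cY_{\ell_0}$, the set $D$ is the primal half-plane from Lemma~\ref{lem:refl}, on a fixed side of $\ell_0$. A function \emph{vanishes on the boundary} if it is zero off $D$.
\item For $T\in\cY_\R$, the set $D$ consists of the dual vertices above $\R$. A function \emph{vanishes on the boundary} if it is odd under complex conjugation.
\end{itemize}
In the second case, $x$ and $\bar x$ are never adjacent. Hence $\R$ is a union of edges and diagonals of tiles, and the tiles in $D$ fill the region above a piecewise linear graph.

In both cases each vertex of $D$ is joined within $D$, by a path of length $O(n)$, to one at height at least $n$ above the boundary line. Also, $f^\pm1_D$ are subharmonic if $f$ is harmonic on $D$ and vanishes on the boundary. For $z$ on the boundary line, put $D(z,\rho)=D\cap B(z,\rho)$. Let $A(z,\rho)$ be a vertex nearest to the point at height $\rho/4$ above $z$.

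\begin{lem}\label{lem:bhp}
Let $f$ and $f_1$ be harmonic on $D(z,\rho)$ and vanish on the boundary. Suppose that $|f|\le1$ and $f_1\ge0$ on $D(z,\rho)$, and that $f_1(A(z,\rho))=1$. Then $|f|\lesssim f_1\lesssim1$ on $D(z,\rho/2)$, and
\[
\osc_{D(z,r)}(f/f_1)\lesssim(r/\rho)^\alpha,\qquad r\le\rho/2.
\]
\end{lem}

\begin{proof}
Let $d(x)$ be one plus the height of $x$. Harnack chains give
\begin{equation}\label{eq:chain}
(d/\rho)^C\lesssim f_1\lesssim(\rho/d)^C\quad\text{on }D(z,3\rho/4).
\end{equation}
By Lemma~\ref{lem:cap}(c), each $x$ has a point $x'$ within distance $Cd(x)$ such that $f_1(x')\ge2f_1(x)$, as long as this ball lies in $B(z,\rho)$. Suppose $f_1$ were very large at a point of $D(z,\rho/2)$, and iterate. By \eqref{eq:chain}, the steps are bounded by a small geometric series. So the sequence would stay in the finite set $D(z,3\rho/4)$, which is absurd. Thus $f_1\lesssim1$ on $D(z,\rho/2)$.

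Now let $g$ be harmonic and vanish on the boundary. Suppose that
\begin{equation}\label{eq:ds}
g\ge-a\ \text{ on }D(z',r),\qquad g\ge Ma\ \text{ on }D(z',r)\cap\{d\ge\delta r\}.
\end{equation}
We claim that \eqref{eq:ds} then holds with $(r/2,c_0a)$ in place of $(r,a)$, provided $\delta r$ exceeds a constant. Harnack's inequality for $g+a$ gives $g+a\ge2c_0Ma$ on $D(z',r/2)\cap\{d\ge\delta r/2\}$, with $c_0$ independent of $\delta$. This is the second condition if $M\ge1/c_0$. Since $g^-1_D$ is supported in $\{d<\delta r\}$, we can apply Lemma~\ref{lem:cap}(c) to it $1/(C\delta)$ times. This gives the first condition if $\delta$ is small.

Iterate until $\delta r$ is bounded, and then compare neighboring values of $g+a$. For large $M$, we find that $g\ge0$ at the vertices of $D(z',r)$ on the normal through $z'$. By \eqref{eq:chain}, this applies to $g=Cf_1\pm f$, with $a=1$, $r=\rho/4$, and any $z'$ within $\rho/2$ of $z$. Hence $|f|\lesssim f_1$.

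Finally, suppose $\lambda_-f_1\le f\le\lambda_+f_1$ on $D(z,r)$. One of the functions $f-\lambda_-f_1$ and $\lambda_+f_1-f$ is at least $\frac12(\lambda_+-\lambda_-)f_1$ at $A(z,r/2)$. By what we have proved, it is $\gtrsim(\lambda_+-\lambda_-)f_1$ on $D(z,r/4)$. Thus the oscillation decays geometrically.
\end{proof}

In both settings, a normalized limit of solutions of Dirichlet problems gives a positive harmonic function $\Psi_T$ on all of $D$ that vanishes on the boundary. By Lemma~\ref{lem:bhp}, it is unique up to a factor.

We also need an ergodic theorem with a rate. Its proof is a Doeblin-type argument.

\begin{lem}\label{lem:ergodic}
Let $m\in\{\R,\ell_0\}$, and fix $r$. Suppose each $T\in\cY_m$ is assigned a positive measure $\mu_T$ and a signed measure $\nu_T$ on $m$. Suppose the pair is covariant, up to a common positive factor, under the translations in $\Lambda$ parallel to $m$. Put $a_T(I)=\nu_T(I)/\mu_T(I)$, and assume the following for intervals of length at least $r$.
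\begin{enumerate}[\rm(i)]
\item Adjacent intervals of equal length have comparable positive $\mu_T$-measure, and $|a_T(I)|\lesssim1$.
\item If $T,T'$ agree on the $\rho$-neighborhood of $I$, and $J$ is a half of $I$, then
\[
\frac{\mu_T(J)}{\mu_T(I)}-\frac{\mu_{T'}(J)}{\mu_{T'}(I)}=O((|I|/\rho)^\alpha).
\]
If also $|I|<2r$, then $a_T(I)-a_{T'}(I)=O((r/\rho)^\alpha)$.
\end{enumerate}
Then there is $a$ such that $a_T(I)=a+O((r/|I|)^\beta)$ for all $T$ and all $|I|\ge r$. The constant and $\beta$ depend only on the constants in the hypotheses.
\end{lem}

\begin{proof}
Let $a_n^+$ and $a_n^-$ be the supremum and infimum of $a_T(I)$ over all $T$ and all $|I|\ge2^nr$. By subdivision, it suffices to consider $|I|<2^{n+1}r$. Put $o_n=a_n^+-a_n^-$.

Suppose $T,T'$ agree on the $2^{n+j}r$-neighborhood of such an $I$. Halving $I$ repeatedly and using (ii), we get
\[
|a_T(I)-a_{T'}(I)|\le e_n:=C2^{-j\alpha}\Big(2^{-n\alpha}+\sum_{i<n}2^{(i-n)\alpha}o_i\Big).
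\]
Choose $T$ and $I$ with $a_T(I)$ arbitrarily close to $a_n^-$, and let $j'=j+C$. By Lemma~\ref{lem:geom}(d), in any tiling of $\cY_m$, the middle third of any interval of length between $2^{n+j'}r$ and $2^{n+j'+1}r$ contains a copy of $I$ with the same $2^{n+j}r$-neighborhood. By (i), the copy carries at least a fraction $\delta=\delta(j)>0$ of the mass. The two remaining pieces have length at least $2^nr$. Hence
\[
a^+_{n+j'}\le(1-\delta)a_n^++\delta(a_n^-+e_n),\qquad o_{n+j'}\le(1-\delta)o_n+\delta e_n.
\]

Suppose $o_i\le M2^{-i\beta}$ for $i\le n$, where $M\ge1$ and $\beta\le\alpha/2$. For a large fixed $j$ we have $e_n\le\frac12M2^{-n\beta}$. Then $o_{n+j'}\le M2^{-(n+j')\beta}$, provided $2^{-j'\beta}\ge1-\delta/2$. The lemma follows by induction.
\end{proof}

We can now identify $\kappa$. Given $\kappa$, write
\[
u_T=\psi_Te^{-\kappa h_T},\qquad U_T(x,y)=\log u_T(y)-\log u_T(x).
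\]
Note that $U_T$ does not depend on the normalizations.

\begin{prop}\label{prop:flip}
There is $\kappa\in\R$ such that $|U_T(x,y)-U_{T'}(x,y)|\lesssim r^{-\beta}$ whenever $T,T'$ are related by a flip whose axis is at distance at least $r$ from $x$ and $y$.
\end{prop}

\begin{proof}
The worm axes form one $\Gamma$-orbit, so we may take $T\in\cY_{\ell_0}$ and $T'=RT$. The function $F=(\psi_T\circ R)/\psi_T$ is harmonic on $D$, and $F\asymp1$ by Lemma~\ref{lem:refl}. By Lemma~\ref{lem:cap}(c), the random walk of the network leaves $D$ almost surely. Thus $F(x)=\sum_{b\in\partial D}\omega_x(b)F(b)$, where $\omega_x$ is the exit distribution from $x$.

Define the flux of a function $f$ at $b\in\partial D$ to be $\sum_{y\in D}c(b,y)f(y)$. Then $\omega_x$ is the flux of the Green function of $D$ with pole $x$. Let $\mu_T$ be the flux of $\Psi_T$, and let $\nu_T=F\mu_T$. We project these measures orthogonally to $\ell_0$. If $x$ has height $d$, Lemma~\ref{lem:bhp} shows that
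\begin{equation}\label{eq:exit}
\omega_x=\lambda_I\big(1+O(d^{-\alpha/2})\big)\mu_T\quad\text{on each interval $I$ of length }\sqrt d,
\end{equation}
where $\lambda_I>0$ is a constant.

We check the hypotheses of Lemma~\ref{lem:ergodic}, with $r$ a constant. Where $T$ agrees with another tiling $T_1\in\cY_{\ell_0}$, the function $\Psi_{T_1}\psi_{T_1}/\psi_T$ is harmonic on $D$ for $T$. So (ii) follows from Lemma~\ref{lem:bhp} and \eqref{eq:holder}.

For (i), let $I,I'$ be adjacent intervals of equal length. By Lemma~\ref{lem:cap}(b,c), $\omega_x(I)\gtrsim1$ at height $|I|$ above $I$. Harnack's inequality and Lemma~\ref{lem:bhp} then give $\omega_x(I')\lesssim\omega_x(I)$ along the half-circle of radius $10|I|$ about $I$. The maximum principle extends this to all more distant $x$. Letting $d\to\infty$ in \eqref{eq:exit}, we obtain $\mu_T(I')\lesssim\mu_T(I)$.

Lemma~\ref{lem:ergodic} and \eqref{eq:exit} now yield $F(x)=a+O(d^{-\beta})$, where $a>0$ does not depend on $T$.

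The arrows of $T$ and $RT$ coincide far from $\ell_0$. Hence $h_T(Rx)-h_T(x)$ equals a constant $n$ far inside $D$. This constant can be read from a bounded patch on the axis, so it does not depend on $T$, by Lemma~\ref{lem:geom}(d).

We claim that $n$ is odd. In the Penrose case, the parity of $h$ distinguishes the indices $\{1,2\}$ from $\{3,4\}$, and $Rx=-\bar x$ exchanges these sets. In the Ammann--Beenker case, the parity of $h$ gives the bipartition, whose classes are exchanged by $Rx=\bar x+i$.

Thus $n\ne0$, and we set $\kappa=(\log a)/n$. Then $u_T(Rx)/u_T(x)=1+O(d^{-\beta})$ in $D$. Replacing $x$ by $Rx$ gives the same estimate on the other side. Since $u_{RT}$ is a multiple of $u_T\circ R$, the proposition follows.
\end{proof}

Combining this with Lemma~\ref{lem:geom}(b) and \eqref{eq:holder}, we get a first estimate. If $T,T'$ agree on $B(x,r)\cup B(y,r)$ and $\rho\ge2|x-y|+r$, then
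\begin{equation}\label{eq:crude}
|U_T(x,y)-U_{T'}(x,y)|\lesssim\big(1+\rho|w(T)-w(T')|\big)\big(r^{-\beta}+(|x-y|/\rho)^\alpha\big).
\end{equation}
This bound is not small when $|x-y|\asymp r$ and $|w(T)-w(T')|\asymp1/r$. To treat that case, we must show that the effects of the distant flips cancel. We first do so for real parameters.

Let $T\in\cY_\R$. By uniqueness, $\psi_T$ is even under conjugation. An even harmonic function $f$ on a ball centered on $\R$ has an odd conjugate $\tilde f$. This is the harmonic function on the dual network whose difference across each edge is $c\nabla f$. The two functions have the same energy, so Lemma~\ref{lem:cap} gives
\begin{equation}\label{eq:conj}
\osc_Bf\lesssim\sigma(B)^{-1}\osc_{CB}\tilde f,\qquad\osc_B\tilde f\lesssim\sigma(B)\osc_{CB}f.
\end{equation}
With the appropriate sign convention, the increment of $f$ along an edge in $\R$ is $2\tilde f/c$, with $\tilde f$ evaluated at the tile above. Along a diagonal in $\R$, it is the sum of $\tilde f/c$ over the two adjoining tiles above.

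Let $f_T$ be an even harmonic function whose conjugate is $\Psi_T$. It increases along $\R$, and consecutive increments are comparable. Interpolate linearly, and from now on let $\mu_T=df_T$ on $\R$. The next lemma says that $f_T$ plays the role of a linear coordinate near the axis.

\begin{lem}\label{lem:taylor}
Let $T\in\cY_\R$. For balls centered on $\R$, and for $r\le\rho/C$, the following hold.
\begin{enumerate}[\rm(a)]
\item $\mu_T(B)\asymp\osc_Bf_T$ and $\mu_T(2B)\lesssim\mu_T(B)$.
\item Let $v$ be an even positive solution on $B_0=B(z,\rho)$, and let $G=\log(v/\psi_T)$. There is $\lambda=O(1/\mu_T(B_0))$ such that
\[
\osc_B(G-\lambda f_T)\lesssim(r/\rho)^\alpha\,\mu_T(B)/\mu_T(B_0)\quad\text{for all }B\subset B(z,r).
\]
\item If $T'\in\cY_\R$ agrees with $T$ on $B_0$, then $f_{T'}$ can be normalized so that $\osc_B(f_{T'}-f_T)\lesssim(r/\rho)^\alpha\mu_T(B)$ for all $B\subset B(z,r)$.
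\end{enumerate}
\end{lem}

\begin{proof}
(a) For $B=B(z,r)$, put $M(B)=\Psi_T(A(z,r))/\sigma(B)$. This quantity is doubling, by Lemma~\ref{lem:cap}. By \eqref{eq:conj} and Lemma~\ref{lem:bhp}, both $\mu_T(B)$ and $\osc_Bf_T$ are $\lesssim M(B)$.

For the converse, let $0\le f\le1$ be even and harmonic in the vertical strip over $B\cap\R$, with $f=0$ to the left of the strip and $f=1$ to the right. By Lemma~\ref{lem:cap}(c), $f$ increases by at least $1/2$ along a segment of $\R$ that stays at distance $\gtrsim r$ from the sides. Near this segment, \eqref{eq:conj} and Lemma~\ref{lem:bhp} give $|\tilde f|\lesssim\Psi_T/M(B)$. The formulas for the increments then show that $f_T$ increases by $\gtrsim M(B)$ along the segment.

(b) Normalize $f=v/\psi_T$ to equal $1$ at a vertex nearest to $z$. By \eqref{eq:holder} and \eqref{eq:conj}, $|\tilde f|\lesssim\sigma(B_0)$ on $B_0/C$. Lemma~\ref{lem:bhp} provides $\lambda=O(1/M(B_0))$ with
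\[
|\tilde f-\lambda\Psi_T|\lesssim(r/\rho)^\alpha\,\Psi_T/M(B_0)\quad\text{on }D(z,Cr).
\]
Now \eqref{eq:conj} gives the assertion for $f$ in place of $G$. In particular, $\osc_Bf\lesssim\mu_T(B)/\mu_T(B_0)$. On $B(z,r)$, the increments of $f$ and of $\log f$ agree up to a factor $1+O((r/\rho)^\alpha)$. So the assertion holds for $G$.

(c) By subtracting and exponentiating, we see that (b) also holds for $G=v/v'$, where $v,v'$ are even positive solutions that coincide at a vertex nearest to $z$. Apply this with $v'=\psi_{T'}$, and with $v$ a multiple of $(f_{T'}+b)\psi_{T'}$. Here $b$ is chosen so that $f_{T'}+b\asymp\osc_{B_0}f_{T'}$ on $B_0$.

Normalize both measures to give $B_0$ mass one. We obtain $\osc_B(f_{T'}-\lambda f_T)\lesssim(r/\rho)^\alpha\mu_T(B)$ with $\lambda=O(1)$. Balls $B$ of bounded radius show that $d\mu_{T'}/d\mu_T=\lambda+O((r/\rho)^\alpha)$ near $z$. Exchanging $T$ and $T'$ shows that this density is also bounded below. So we can take $\lambda\asymp1$ and divide by it.
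\end{proof}

\begin{prop}\label{prop:mirror}
Let $m$ be an image of $\R$ under $\Gamma$, with $\dist(z,m)\le Lr$. Suppose that the parameters $w_1,w_2$ of $T_1,T_2$ lie on $m^*$ and in one cell of $B(z,2r)$, at distance at least $1/(Lr)$ from its boundary. Then
\[
|U_{T_1}(x,y)-U_{T_2}(x,y)|\lesssim r^{-\beta}\quad\text{for all vertices }x,y\in B(z,r).
\]
\end{prop}

\begin{proof}
We may assume that $m=\R$ and $|z|\lesssim r$. For regular real $v$ in the cell, write $U(v)=U_{T_v}(x,y)$. Below, $t$ runs over $\Lambda\cap\R$. By covariance,
\[
U_{T_v}(x+t,y+t)=U(v-t^*)\quad\text{whenever $v-t^*$ is in the cell.}
\]
Let $N$ be a small power of $r$, to be chosen, and put $\rho=N^3r$. Fix $t_0\in\Lambda\cap\R$ such that $\varepsilon=t_0^*$ is positive and $\varepsilon\asymp1/\rho$. Let $\chi_i$ rise linearly from $0$ to $1$ on $[w_i,w_i+1/(Nr)]$ and be constant on either side. Put $\chi=\chi_1-\chi_2$. This function is supported well inside the cell, in an interval of length $\lesssim1/r$.

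\emph{Step 1: averaging the increments of $f_T$.} For $T=T_v\in\cY_\R$, define
\[
\nu_T=\sum_t\chi(v-t^*)\big(f_T(y+t)-f_T(x+t)\big)\delta_t.
\]
By (A1), each interval of length $r$ contains $O(1)$ of the contributing $t$. By Lemma~\ref{lem:taylor}(a), each term is $O(\mu_T(B(t,r)))$. If two tilings agree on a ball of radius $\rho'$, their weights $\chi$ differ by $O(Nr/\rho')$, by Lemma~\ref{lem:geom}(a).

Together with Lemma~\ref{lem:taylor}(a,c), these facts verify the hypotheses of Lemma~\ref{lem:ergodic}, with $Nr$ in place of $r$. So there is $a=O(1)$, independent of $v$, with
\begin{equation}\label{eq:avg}
\nu_T(J)=\big(a+O(N^{-\beta})\big)\mu_T(J)\quad\text{for }|J|\asymp N^2r.
\end{equation}

\emph{Step 2: averaging the increments of other solutions.} Let $I=[b,b')$ have length $\asymp\rho$, with $b,b'$ vertices. Suppose $T_v,T_{v'}\in\cY_\R$ agree on the $\rho$-neighborhood of $I$, and put $G=\log(\psi_{T_{v'}}/\psi_{T_v})$. Cut $I$ at vertices into intervals $J$ of length $\asymp N^2r$. Near each $J$, replace $G$ by a multiple of $f_{T_v}$, using Lemma~\ref{lem:taylor}(b), and apply \eqref{eq:avg}. The error from $J$ is $O(N^{-\beta}\mu_{T_v}(J)/\mu_{T_v}(I))$. Summing over $J$, we get
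\begin{equation}\label{eq:LS}
\sum_{t\in I}\chi(v-t^*)\big(G(y+t)-G(x+t)\big)=a\big(G(b')-G(b)\big)+O(N^{-\beta}).
\end{equation}
The same lemma gives $\sum|G(y+t)-G(x+t)|\lesssim1$, where the sum is over all $t\in I$ with $v-t^*$ in the cell. Hence \eqref{eq:LS} remains true if the argument of $\chi$ is shifted by at most $\varepsilon$.

\emph{Step 3: comparing a tiling with its translate.} Fix a regular $w\in\R$. Consider the worm axes $\ell$ such that $\ell^*$ meets $[w,w+\varepsilon]$. By (A2), they cross $\R$ at points that are $\gtrsim\rho$ apart. Choose vertices $b_0<b_1<\cdots$ of $T_w$ on $\R$, at distance $\gtrsim\rho$ from all these axes, with $b_{j+1}-b_j\asymp\rho$. For regular $v\in[w,w+\varepsilon]$, put
\[
S_j(v)=\sum_{b_j\le t<b_{j+1}}\chi(w-t^*)\,U(v-t^*)-a\,U_{T_v}(b_j,b_{j+1}).
\]
By (A1), boundedly many points cut $[w,w+\varepsilon]$ into pieces on which $T_v$ is constant in the $\rho$-neighborhood of $[b_j,b_{j+1}]$. On each piece the height terms do not change, so $S_j$ varies by $O(N^{-\beta})$, by \eqref{eq:LS}. At each cut point, each of the $O(N^3)$ terms of $S_j$ jumps by $O(r^{-\beta})$, by \eqref{eq:crude}. Therefore
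\[
|S_j(w+\varepsilon)-S_j(w)|\lesssim e:=N^{-\beta}+N^3r^{-\beta}.
\]

Sum over $j<n$. Since $T_{w+\varepsilon}=T_w+t_0$, the terms containing $a$ add up to
\[
a\big(U_{T_w}(b_n-t_0,b_n)-U_{T_w}(b_0-t_0,b_0)\big).
\]
This is bounded as $n\to\infty$, by \eqref{eq:local}. Divide by $n$ and let $n\to\infty$. By Weyl's theorem, the numbers $t^*$ in a bounded interval, ordered by $t$, are equidistributed, with a fixed positive density. The function $U$ is bounded and is continuous at regular points, so it is Riemann integrable. We conclude that
\[
\Big|\frac1\varepsilon\int\chi(v)\big(U(v+\varepsilon)-U(v)\big)\,dv\Big|\lesssim e.
\]

The left side equals $|\int(g_1-g_2)U\,dv|$, where $g_i(v)=(\chi_i(v)-\chi_i(v-\varepsilon))/\varepsilon$. Each $g_i$ is a probability density supported within $2/(Nr)$ of $w_i$. On its support, \eqref{eq:crude} with radius $Nr$ gives $U=U_{T_i}(x,y)+O(r^{-\beta}+N^{-\alpha})$. The choice $N=r^{\beta/4}$ completes the proof.
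\end{proof}

\begin{prop}\label{prop:local}
If $T,T'$ agree on $B(x,r)\cup B(y,r)$ and $|x-y|\le Lr$, then $|U_T(x,y)-U_{T'}(x,y)|\lesssim r^{-\beta}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:geom}(b) and Proposition~\ref{prop:flip}, it suffices, after enlarging $r$, to treat the case where $y\in B(x,r)$ and the tilings agree on $B(x,3r)$. By \eqref{eq:holder}, we may take both tilings regular.

Let $Z_j$ be the cell of $B(x,2^{j+1}r)$ containing $w(T)$. Then $w(T')\in Z_0$. Consider the images $m$ of $\R$ under $\Gamma$ that are parallel to $1$ or $\zeta$ and satisfy $\dist(x,m)\le L_12^jr$. By (A1), the lines $m^*$ form a grid of mesh $O(1/(L_12^jr))$.

Fix a large $L_1$. By Lemma~\ref{lem:geom}(c), the $j$th grid has a node $w_j\in Z_j$ at distance $\gtrsim1/(2^jr)$ from $\partial Z_j$. By convexity, $w_j$ and $w_{j+1}$ are joined by boundedly many segments of the next grid, all at distance $\gtrsim1/(2^jr)$ from $\partial Z_j$. By Proposition~\ref{prop:mirror}, the values of $U(x,y)$ at tilings with parameters $w_j$ and $w_{j+1}$ differ by $O((2^jr)^{-\beta})$.

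By \eqref{eq:holder}, these values converge to $U_T(x,y)$. So $U_T(x,y)$ is within $O(r^{-\beta})$ of the value at $w_0$. The same argument applies to $T'$, with the same $w_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KK}]
We first show that
\begin{equation}\label{eq:return}
|U_T(x,x+t)|\lesssim r^{-\beta}
\end{equation}
whenever $t\in\Lambda$, $|t|\le Lr$, and $T$ agrees with $T-t$ on $B(x,r)$.

By Lemma~\ref{lem:geom}(d), there is a half-turn $g\in\Gamma$ with $|gx-x|\lesssim r$ such that $gT$ agrees with $T$ on $B(gx,3Lr)$. Put $y=g(x+t)=gx-t$. Proposition~\ref{prop:local}, applied to $gT$ and $T$, gives
\[
U_T(y,y+t)=-U_T(x,x+t)+O(r^{-\beta}).
\]
The tilings $T$ and $T-t$ also agree on $B(y,r)$. Applying the proposition to them gives $U_T(x,y)=U_T(x+t,y+t)+O(r^{-\beta})$, that is,
\[
U_T(y,y+t)=U_T(x,x+t)+O(r^{-\beta}).
\]
The two relations imply \eqref{eq:return}.

Fix a tiling $T_*$ and a vertex $x_*$ of it. Let $P_n$ be the set of points $x_*+t$, $t\in\Lambda$, such that $T$ agrees with $T_*+t$ on $B(x_*+t,2^n)$. These sets decrease, and $P_n$ is $C2^n$-dense.

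From any point of $P_n$, move successively to a nearest point of $P_{n+1},P_{n+2},\dots$. Any two such sequences are eventually within $O(2^j)$ of each other at level $j$. Summing \eqref{eq:return}, we find that $\osc_{P_n}\log u_T\lesssim2^{-n\beta}$. We may therefore normalize $u_T$ so that $|\log u_T|\lesssim2^{-n\beta}$ on $P_n$ for all large $n$. This normalization commutes with translations by $\Lambda$. By \eqref{eq:local}, $u_T\asymp1$ everywhere.

If $T,T'$ agree on $B(x,r)$, their sets $P_n$ have a common point in $B(x,r/2)$ for some $n$ with $2^n\asymp r$. Proposition~\ref{prop:local} then gives $|u_T(x)-u_{T'}(x)|\lesssim r^{-\beta}$. With Lemma~\ref{lem:geom}(d), this shows that $\sup u_T$ does not depend on $T$. For $g\in\Gamma$, the function $u_{gT}\circ g$ is a multiple of $u_T$ with the same supremum. Hence the two are equal, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ids}}

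We recall how the heights behave under substitution \cite{Su,RGS,MJKMP}. Let $T_0$ have parameter $0$, and let $Sx=-sx$. Then $T_0$ is obtained from $ST_0$ by the usual subdivision of tiles.

Assign to a Penrose tile the height of its vertex of index $1$ or $4$. Assign to an Ammann--Beenker tile the mean height of its vertices. After adding a constant to $h$, the tiles in $S\Delta$ have heights $-h(\Delta)+j$, where the shifts $j$ depend only on the shape of $\Delta$. Record each tile by $\xi^j$, and each half tile by $\xi^j/2$. The subdivision rules give the matrices
\[
M(\xi)=\begin{pmatrix}1+\xi&1\\1&\xi^{-1}\end{pmatrix},\qquad
M(\xi)=\begin{pmatrix}1+2\xi&2\xi^{1/2}(1+\xi)\\2\xi^{1/2}&1+2\xi\end{pmatrix}
\]
for the orders (thick, thin) and (square, rhombus), respectively. For $\xi=e^{2\kappa}$, the positive matrix $M(\xi^{-1})M(\xi)$ has determinant $1$ and trace $s^{2\dd}+s^{-2\dd}$, in agreement with \cite{MJKMP}. By the Perron--Frobenius theorem, on $T_0$ we have
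\begin{equation}\label{eq:subst}
h(Sx)=-h(x)+O(1),\qquad\sum_{x\in B(0,r)}e^{2\kappa h(x)}\asymp r^{\dd}.
\end{equation}

\begin{lem}\label{lem:time}
Let $V(B)=\sum_{x\in B}\psi_T(x)^2$. For every $T\in\cT$ and every ball $B$ of radius $r$, we have $V(2B)\lesssim V(B)$ and $V(B)/\sigma(B)\asymp r^\dd$.
\end{lem}

\begin{proof}
For a fixed $L$, the images of $B/2$ under the $L$-symmetries cover $2B$. So doubling follows from \eqref{eq:invariance}.

On $T_0$ we have $c\asymp e^{2\kappa h}$, by Theorem~\ref{thm:KK}. By \eqref{eq:subst}, the conductances near $Sx$ are comparable to the dual conductances near $x$. Transferring test functions by $S$ gives $\sigma(B(0,sr))\asymp\sigma^\dagger(B(0,r))$. (Bounded changes of the radii do not matter, by a covering and Lemma~\ref{lem:cap}(a).) Lemma~\ref{lem:cap}(a) now forces $\sigma(B(0,r))\asymp1$. With \eqref{eq:subst}, this proves the claim for $B(0,r)$ in $T_0$.

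By doubling, the claim holds for all balls of radius $r$ within distance $Cr$ of the origin in $T_0$. The pattern of $T$ on $5B$ occurs around one of these balls, by Lemma~\ref{lem:geom}(d). The general case follows from \eqref{eq:holder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ids}]
We use the following theorem of Grigor'yan and Telcs \cite{GT}. Consider a network with vertex weights $\pi(x)=\sum_yc(x,y)$, whose transition probabilities $\mathcal P(x,y)=c(x,y)/\pi(x)$ are bounded below on edges. Suppose that $\pi$ is doubling and that the elliptic Harnack inequality holds. Suppose also that, for a large fixed $L$, the resistance between $B(x,r)$ and the complement of $B(x,Lr)$ is comparable to $r^\dd/\pi(B(x,r))$, where $\dd\ge2$. Then two-sided sub-Gaussian estimates hold, and in particular
\[
\mathcal P^n(x,x)+\mathcal P^{n+1}(x,x)\asymp\pi(x)/\pi(B(x,n^{1/\dd})).
\]

In our network $\pi=q\psi_T^2\asymp\psi_T^2$, and graph distance is comparable to Euclidean distance. By Lemma~\ref{lem:cap}(b,c), the equilibrium potential of $B$ relative to $LB$ is bounded away from $1$ outside $2B$. So the resistance in question is comparable to $1/\sigma(B)$. The hypotheses therefore follow from Theorem~\ref{thm:harnack} and Lemma~\ref{lem:time}. Summing over balls of radius $n^{1/\dd}$, we find that the spatial mean of $\mathcal P^{2n}(x,x)$ is comparable to $n^{-2/\dd}$.

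The operator $1-\mathcal P$ is unitarily equivalent to $q^{-1/2}Hq^{-1/2}$. Let $\tilde k$ be its integrated density of states. By the min-max principle, $k(\varepsilon/C)\le\tilde k(\varepsilon)\le k(C\varepsilon)$. Since the graph is bipartite, $d\tilde k$ is symmetric about $1$. Thus
\[
\int_{[0,1]}(1-\varepsilon)^{2n}\,d\tilde k(\varepsilon)\asymp n^{-2/\dd}.
\]
Taking $n\asymp1/\varepsilon$ gives $\tilde k(\varepsilon)\lesssim\varepsilon^{2/\dd}$. By this upper bound, for a large constant $C'$, the range $\varepsilon>C'/n$ contributes at most half of the integral. Hence $\tilde k(C'/n)\gtrsim n^{-2/\dd}$, which is the lower bound.
\end{proof}

\end{document}
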